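\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

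\title{The Koecher principle for $Z(\fg)$--finite functions and the conjecture of Miatello and Wallach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Miatello and Wallach conjectured that, for an irreducible lattice $\Gamma$ in a semisimple group $G$ of real rank at least two, every $K$--finite, $Z(\fg)$--finite function on $\Gamma\backslash G$ has moderate growth. Our first main result proves this unless $G$ is simple, its restricted root system is $C_r$, $BC_r$ or $G_2$, and one specified maximal parabolic subgroup is rational. Our second shows that in every remaining case the conjecture fails for a subgroup of finite index. Thus it is true for $SL(n,\Z)$, $n\geq3$, and false for $Sp(4,\Z)$. As an application we determine when all maps from Harish-Chandra modules to $C^\infty(\Gamma\backslash G)$ extend to the Casselman-Wallach globalization.
\end{abstract}

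\section{Introduction}

An automorphic form is a smooth function on $\Gamma\backslash G$ that is $K$--finite, $Z(\fg)$--finite and of moderate growth. The third condition is the link with the Casselman-Wallach (CW) globalization: a functional on a Harish-Chandra module extends to that globalization exactly when its matrix coefficients have moderate growth. This is the condition that Wallach \cite{W2} verifies, locally uniformly in the parameter, in order to continue $C^\infty$ Eisenstein series (see also \cite{BK}). Here we ask when it follows from the other two.

The modular function $j$ shows that it does not follow for $SL(2,\Z)$. For holomorphic forms in higher rank it does, by the principle of G\"otzky and Koecher \cite{Ko}. Miatello and Wallach \cite{MW} conjectured that it is redundant for every irreducible lattice in real rank at least two, and they proved this for certain lattices in products of groups of rank one. Miller and Trinh \cite{MT} obtained partial results for $K$--invariant eigenfunctions for $SL(3,\Z)$, under additional hypotheses of growth or convergence. We know of no complete result for any non-uniform lattice in a simple group of higher rank.

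We settle the question for every commensurability class. Say that $\Gamma$ has an \emph{exceptional cusp} if $G$ is simple and some rational parabolic subgroup is the one defined by a longest root in type $C_r$ or $BC_r$, or by a short root in type $G_2$. If there is no exceptional cusp then the conjecture is true, with no a priori bound on the function (Theorem \ref{main}). This covers all irreducible lattices in non-simple groups, and all lattices in groups of restricted type $A_r$, $B_r$ ($r\geq3$), $D_r$, $E_r$ or $F_4$. If there is an exceptional cusp then the conjecture fails for a subgroup of finite index (Theorem \ref{counter}). The counterexamples use suitable $K$--types, and we do not decide what happens for $K$--invariant functions at an exceptional cusp.

The positive result comes from a theorem of Hartogs type: solutions of the differential equations given by $Z(\fg)$ extend from the outside of a horoball across its boundary (Theorem \ref{hartogs}). The idea of deducing the Koecher principle from concavity at infinity is due, in the holomorphic case, to Andreotti and Grauert \cite{AG} and Borel \cite{B2}. For elliptic systems with regular characteristics the relevant Levi form appears in the work of Kashiwara and Kawai \cite{KK}. Our characteristic variety is the nilpotent cone, which is singular, and the exceptional cases come from its singularities. We deal with them by combining FBI transforms \cite{S} with the lemmas of Jensen and Alexandrov, as used in the theory of viscosity solutions \cite{CIL}. The counterexamples are Poincar\'e series in the manner of \cite{MW}, with a theta series in place of a character. Section 7, which contains them, uses only Definition \ref{exc} and the definition of an exceptional cusp in Section 6.

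\section{Exceptional directions and the nilpotent cone}

Throughout, $G$ is a connected semisimple Lie group with finite center, without compact factors, and of real rank at least two. Let $K$ be a maximal compact subgroup, $\theta$ the Cartan involution and $\fg=\fk\oplus\fp$. The Killing form, extended bilinearly to $\fg_\C$, is written $\ip{\cdot}{\cdot}$. Roots are restricted roots and ranks are real ranks.

\begin{definition}\label{exc}
A vector $H\in\fp$ is exceptional if $\fg$ is simple and $H$ is $K$--conjugate to a positive multiple of a root $\beta$, where either the root system is $C_r$ or $BC_r$ (including $B_2=C_2$) and $\beta$ is a longest root, or it is $G_2$ and $\beta$ is short. The parabolic subgroup defined by $H$ is then called exceptional. A unit vector $H\in\fp$ is good if it is not exceptional and has a non-zero component in every simple ideal of $\fg$.
\end{definition}

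In this section $H$ is good, $Y\in\fp$, and $\xi=H+iY$ is nilpotent. Let $\fz$ be the centralizer of $H$ and $Y$ in $\fg$. A nilpotent element is orthogonal to its centralizer, so $\fz\perp H$. By \cite{KR} there is an $\mathfrak{sl}_2$--triple $(h,\xi,\xi^-)$, with $h\in\fk_\C$ and $\xi^-\in\fp_\C$, in the complex Lie algebra generated by $H$ and $Y$. It commutes with $\fz$. Fix a maximal abelian subspace $\fa'$ of $\fz\cap\fp$ and a maximal abelian subspace $\fa$ of $\fp$ containing $H$ and $\fa'$. For $c\in\fa'$ let $\fl$ be the centralizer of $c$, and put
\[
\fl'=[\fl,\fl],\qquad \fp'=(\fl'\cap\fp)_\C,\qquad \fz'=\fz_\C\cap\fp'.
\]
Note that $\xi\in\fp'$, since $\xi$ is nilpotent.

\begin{lemma}\label{levi}
One can choose $c$ so that $\fl'$ has rank at least two and there exists $w\in\fp'$, commuting with $\xi^-$ and orthogonal to $\xi$ and $\fz$, that commutes with no non-zero element of $\fz'$.
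\end{lemma}

\begin{proof}
First take $c$ generic in $\fa'$. Then $\fz\cap\fp\cap\fl=\fa'$ is central in $\fl$, so $\fz'=0$. If $\fl'$ has rank at least two we take $w=0$.

Otherwise $\fl'$ has rank one. As it contains $H$, the algebra $\fg$ is simple, $H$ is proportional to a root $\beta$, and $\fa'=\fa\cap H^\perp$. Since $H$ is not exceptional, $\pm\beta$ are the only roots proportional to $H$, and the non-compact part of $\fl'$ is some $\mathfrak{so}(k,1)$. It follows that $H$ and $Y$ generate a copy of $\mathfrak{sl}(2,\R)$, that $\xi^-$ is a multiple of $\bar\xi$, and that $h$ is conjugate to the coroot of $\beta$ in the complexification of this copy. It also follows that
\begin{equation}\label{rankone}
\text{a vector in $\fp_\C$ of $h$--weight $-2$ that commutes with $\fa'$ lies in $\C\xi^-$.}
\end{equation}
The Dynkin diagrams show that $\beta$ lies in a plane whose roots form one of the following systems: $A_2$; $C_2$ or $BC_2$ with $\beta=e_1+e_2$; or $G_2$ with $\beta$ long. Now choose $c$ generic in the orthogonal complement of this plane. Then $\fl'$ has rank two, and $\fa''=\fa'\cap\fl'$ is a line that is maximal abelian in $\fz\cap\fp\cap\fl'$. Let $E_k$ be the space of $h$--weight $-k$ in $\fl'_\C$. It is zero for $k>2$, so $E_1$ and $E_2$ commute with $\xi^-$. They are $\theta$--stable and orthogonal to $\fz$, and $\fa''$ interchanges their parts in $\fk_\C$ and $\fp_\C$.

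\emph{Type $A_2$.} No root is orthogonal to $\beta$, so $\fz'=\fa''_\C$. This line acts injectively on $E_1\neq0$. Take any non-zero $w\in E_1\cap\fp_\C$.

\emph{Type $C_2$ or $BC_2$.} The roots $2e_1$ and $2e_2$ give non-zero weights of $\fa''$ on $E_2$. Hence $E=E_2\cap\fp_\C\cap\xi^\perp$ is non-zero. The antilinear map $\iota(x)=(\ad\xi^-)^2\bar x$ preserves $E_2$, $E$ and $\C\xi^-$. Its square is a scalar on $E_2$, and this scalar is positive because $\iota$ preserves a line. Take $w\neq0$ in $E$ with $\iota(w)\in\R w$. The centralizer of $w$ in $\fz'$ is then stable under complex conjugation. A non-zero real element of $\fz'$ is conjugate into $\fa''$ by $\exp(\fz\cap\fk\cap\fl')$, which fixes the triple. By (\ref{rankone}) it cannot commute with $w$, because $w\notin\C\xi^-$.

\emph{Type $G_2$.} Here $\fg$ is split or complex and $\fz$ is $\mathfrak{sl}_2$. If $\fg$ is complex, then $\fz'\cong\mathfrak{sl}(2,\C)$, and $E_1\cap\fp_\C$ is the space of binary cubics. If $\fg$ is split, then $E_1$ is the space of binary cubics, and in suitable coordinates $E_1\cap\fp_\C$ is spanned by $x^3$ and $xy^2$. In both cases take for $w$ a cubic with three distinct roots. Its stabilizer in $\mathfrak{sl}(2,\C)$ is zero.
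\end{proof}

Fix such a $c$. Let $\mathcal C\subset\fp'$ be the tangent cone at $\xi$ to the variety of nilpotent elements of $\fp'$, and set
\[
\fe=\{v\in\fp'\mid[\xi,v]=0,\ v\perp H,\ v\perp\fz'\}.
\]

\begin{proposition}\label{cone}
There is a non-zero polynomial $p$ on $\fe^*$ such that $p(\ip{x}{\cdot}_{|\fe})=0$ for every $x\in\mathcal C$ orthogonal to $\fz'$.
\end{proposition}

\begin{proof}
Put $\fk'=(\fl'\cap\fk)_\C$, and denote centralizers by superscripts. The nilpotent elements of $\fp'$ have codimension equal to the rank of $\fl'$ \cite{KR}, so $\mathcal C$ has codimension at least two. It is orthogonal to $\xi$, and it is stable under translation by $[\fk',\xi]$ and under the adjoint action of $\exp\fk'^{\xi}$. So it is the inverse image of a closed subvariety $\overline{\mathcal C}$, of codimension at least two, in the dual of
\[
\fp'^{\xi}=\C\xi\oplus\fz'\oplus\fe .
\]
Identify $\fe^*$ with the annihilator of $\C\xi\oplus\fz'$. We must show that $\overline{\mathcal C}$ does not contain $\fe^*$.

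The vector $w$ of Lemma \ref{levi} defines a point of $\fe^*$. If $\overline{\mathcal C}\supset\fe^*$, then $\overline{\mathcal C}$ contains $\exp(\fk'^{\xi})\cdot\fe^*$. The annihilator of $\fe^*+\fk'^{\xi}\cdot w$ consists of the $a\xi+v$, $v\in\fz'$, with $[v,w]\perp\fk'^{\xi}$. But $[v,w]\in\fk'^{\xi^-}$, which is paired non-degenerately with $\fk'^{\xi}$. So $[v,w]=0$, and $v=0$. Thus $\overline{\mathcal C}$ has codimension at most one, a contradiction.
\end{proof}

\section{Three lemmas on plurisubharmonic functions}

We abbreviate plurisubharmonic to psh. Two standard facts will be used repeatedly (cf. \cite{H}). A psh function on $\C^d$ that is bounded above is constant. A psh function on the ball of radius $r$ that is at most $M$, and at most $0$ at real points, is at most $CM|\im z|/r$ on the ball of radius $r/2$. We call the second fact the two constants estimate.

A complex linear form $\eta$ is a \emph{covector} of $u$ at $z$ if $u(z)$ is finite and there is a smooth $\psi$, with $d\psi(z)=\re\eta$, such that $u-\psi$ has a local maximum at $z$. The \emph{upper limit} of a sequence $u_n$ is
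\[
u(z)=\limsup_{n\to\infty,\ z'\to z}u_n(z').
\]

\begin{lemma}\label{stable}
Let $u_n$ be psh and locally uniformly bounded above. Then the upper limit $u$ is psh (or $-\infty$). Every covector of $u$ at $z$ is, along a subsequence, a limit of covectors of $u_n$ at points $z_n\to z$ with $u_n(z_n)\to u(z)$.
\end{lemma}

\begin{proof}
By Hartogs' lemma, $u$ is the upper regularization of $\limsup u_n$, and so it is psh. For the second assertion add $|z'-z|^4$ to $\psi(z')$, and let $z_n$ maximize $u_n-\psi$ on a small closed ball about $z$.
\end{proof}

\begin{lemma}\label{symbol}
Let $T_n$ be holomorphic vector valued functions and let $\tau_n\to\infty$. Assume that $\tau_n^{-1}\log|T_n|$ is locally uniformly bounded above, with upper limit $u$. Let $P$ be a holomorphic matrix differential operator with scalar principal symbol $p$, and assume that $PT_n=O(e^{-b\tau_n})$ locally uniformly. If $u(z)>-b$ and $\eta$ is a covector of $u$ at $z$, then $p(z,\eta)=0$.
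\end{lemma}

\begin{proof}
Take $z_n$ as in the previous proof. On compact sets the functions $\zeta\mapsto T_n(z_n+\zeta/\tau_n)/|T_n(z_n)|$ are bounded by $\exp(\re\eta(\zeta)+o(1))$. By Liouville's theorem a subsequence converges to $e^{\eta(\zeta)}$ times a unit vector. Now divide $PT_n(z_n)$ by $\tau_n^{\operatorname{ord}P}|T_n(z_n)|$ and pass to the limit.
\end{proof}

\begin{lemma}\label{flat}
Let $\omega$ be an alternating form on a real Euclidean space $\fs$, extended bilinearly to $\fs_\C$. Let $\fe\subset\fs_\C$ be a complex subspace with $\omega(\re v,\im v)>0$ for all non-zero $v\in\fe$, and let $p\neq0$ be a polynomial on $\fe^*$. Then there is no psh function $w$ on $\fs_\C$ such that $w(0)=0$, $w(m)\leq C|m||\im m|$, and
\begin{equation}\label{twisted}
p\big((\zeta+\tfrac i2\omega(m,\cdot))_{|\fe}\big)=0
\end{equation}
for every $m$ and every covector $\zeta$ of $w$ at $m$.
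\end{lemma}

\begin{proof}
Suppose that $w$ exists. For small $\lambda>0$ put
\[
w_\lambda(m)=\sup_{k}\big\{w(m+k)+\re\tfrac i2\omega(k,m)-|k|^2/\lambda\big\}.
\]
This function is finite, psh and semiconvex, and $w_\lambda(m)\leq C|m||\im m|+C'\lambda|m|^2$. Suppose it has differential $\re\zeta$ at $m$ and the supremum is attained at $k$. Then $\zeta-\frac i2\omega(k,\cdot)$ is a covector of $w$ at $m+k$. So (\ref{twisted}) holds for $w_\lambda$ wherever it is differentiable.

Let $\kappa>0$. For $\lambda$ small and $A$ large, $w_\lambda-\kappa|m|^2-A|\im m|^2$ attains a maximum. By the theorem of Alexandrov and the lemma of Jensen (\cite{CIL}, Theorem A.2 and Lemma A.3) there is a set of positive measure on which $w_\lambda$ is twice differentiable and its real Hessian $B$ satisfies
\begin{equation}\label{upper}
B(a,a)\leq3\kappa|a|^2\qquad(a\in\fs).
\end{equation}
At each point of this set some partial derivative $p'$ of $p$, possibly $p$ itself, vanishes at the argument in (\ref{twisted}) and has non-zero gradient there. Shrink the set so that $p'$ is the same throughout, and take a point of density. Let $v=a+ib\in\fe$ be the gradient of $p'$ at that point. Differentiating the equation $p'=0$ gives, for all $V\in\fs_\C$,
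\[
B(V,v)=-\re\tfrac i2\omega(V,v),\qquad B(V,iv)=\tfrac12\re\omega(V,v).
\]
We have $\bar v=2a-v$ and $i\bar v=2b+iv$. Since $w_\lambda$ is psh,
\[
0\leq B(\bar v,\bar v)+B(i\bar v,i\bar v)=4\big(B(a,a)+B(b,b)-\omega(a,b)\big).
\]
By (\ref{upper}), $\omega(a,b)\leq3\kappa|v|^2$. This is false when $\kappa$ is small.
\end{proof}

\section{Solutions outside a horoball}

Let $X=G/K$, with base point $o$. Fix a finite dimensional unitary $K$--module $E$ and an ideal $\mathcal I$ of finite codimension in $Z(\fg)$. A \emph{solution} on an open subset of $X$ is a smooth $E$--valued function $F$ on its inverse image in $G$ with $F(gk)=k^{-1}F(g)$ and $\mathcal IF=0$. Left translates of solutions are solutions, and $|F|$ is a function on $X$.

Fix a unit vector $H\in\fp$ and put $a_t=\exp tH$. A \emph{frame} consists of an element $c\in\fp$ that commutes with $H$ and is orthogonal to it, a maximal abelian subspace $\fa$ containing $c$ and $H$, and a lexicographic order on the roots that begins with $c,H$. Let $\fl$ be the centralizer of $c$ and let $\fn'$ be the sum of the positive eigenspaces of $\ad c$. Let $\fs_L$ be the sum of $\fa\cap H^\perp$ and the positive root spaces in $\fl$. Then $\fs=\fn'\oplus\fs_L$ is the Lie algebra of a group $\Sigma=N'\Sigma_L$, and $(s,t)\mapsto sa_to$ is a diffeomorphism of $\Sigma\times\R$ onto $X$. For $v=n+m\in\fn'\oplus\fs_L$ put $s(v)=\exp n\exp m$. Projection to $\fp$ identifies $\fs$ with $H^\perp$ and gives it a norm. Using left invariant vector fields and the Killing form, we identify complex covectors on the group $\Sigma\exp\R H$ with elements of $\fp_\C$.

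If $c=0$ we write $\Sigma_0$ for $\Sigma$, and we define $\varphi_H(sa_to)=t$ for $s\in\Sigma_0$. This is the negative of a Busemann function, so it is concave along geodesics. Put $X^-=\{\varphi_H<0\}$, the exterior of a horoball. For every frame
\begin{equation}\label{below}
\varphi_H(sa_to)\leq t\qquad(s\in\Sigma).
\end{equation}
Indeed, let $x\in\Sigma_La_to$ and $n\in N'$. The function $\varphi_H$ equals $t$ on the geodesic $\exp(rc)x$. The geodesic $n\exp(rc)x$ approaches this one as $r\to+\infty$. A concave function with a finite limit at $+\infty$ is non-decreasing, so $\varphi_H(nx)\leq t$.

We record three properties of the equations.

(A) Each element of $Z(\fg)$ satisfies a polynomial equation modulo $\mathcal I$. So solutions are annihilated by left invariant operators on $\Sigma\exp\R H$ whose principal symbols are scalar, and are powers of homogeneous generators of the invariant polynomials on $\fg$. The common zeros of these symbols are the nilpotent elements of $\fp_\C$. One of the operators, $P$, has as its symbol a power of $\ip{\cdot}{\cdot}$.

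(B) $P$ is elliptic with analytic coefficients. By homogeneity, a solution on a ball of radius $d\leq1$ extends holomorphically to the concentric complex ball of radius $c_0d$, with $c_0>0$ fixed. The extension is bounded in terms of $d$ and the supremum on the real ball.

(C) The hypersurfaces $t=t_0$ are non-characteristic for $P$. We use the Cauchy-Kowalevski theorem in the following form (\cite{T}, \S17), for $(s,t)$ and $t_0$ near the origin. There is a constant $A$ such that Cauchy data at $t_0$ that are holomorphic on $|s-s_0|<\rho$ give a holomorphic solution of $Pu=0$ on the cone $|s-s_0|+A|t-t_0|<\rho$. On any smaller cone, $u$ is bounded by a constant times the supremum of the data plus the supremum of $Pu$. This estimate also holds for functions that are holomorphic in $s$ and smooth in real $t$.

\begin{theorem}\label{hartogs}
If $H$ is good, then every solution on $X^-$ extends analytically to a neighborhood of $o$.
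\end{theorem}

The proof occupies the rest of this section and the next. We assume that $F$ is a solution on $X^-$ that does not extend. Families indexed by $(j,\tau)$ will appear; $o(1)$ refers to the limit in which first $\tau\to\infty$ and then $j\to\infty$.

\begin{lemma}\label{packets}
There is a unit vector $Y\in H^\perp$ and, for each $j\geq1$, a sequence $\tau\to\infty$, solutions $f_{j,\tau}$ on $X^-$, and numbers $t_{j,\tau}\to t_j<0$ with $t_j\to0$, having the following properties.

1. For fixed $j$ the $f_{j,\tau}$ are bounded on compact subsets of $X^-$.

2. $|f_{j,\tau}(a_{t_{j,\tau}})|\geq e^{-\tau/j}$.

3. For any frame there are $b>0$ and holomorphic functions $G_{j,\tau}$ on a fixed neighborhood of $0$ in $\fs_\C$ such that $f_{j,\tau}(s(v)a_{t_{j,\tau}})=G_{j,\tau}(v)+O_j(e^{-b\tau})$ for real $v$, and
\[
\tau^{-1}\log|G_{j,\tau}(v)|\leq-\ip{Y}{\im v}+C|v||\im v|+o(1).
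\]
\end{lemma}

\begin{proof}
Let $d=\dim\Sigma_0$ and let $\chi$ be a cutoff function on $\Sigma_0$, with small support, equal to one near the identity. For $\tau>0$ and a unit vector $Y\in H^\perp$ put
\[
k_{\tau,Y}(v)=(1-i\ip{Y}{v})e^{-\tau(\ip vv+i\ip Yv)},
\]
\[
F_{\tau,Y}(g)=\int\chi(\exp v)k_{\tau,Y}(v)F(\exp(v)g)\,dv .
\]
These are solutions on $X^-$, bounded on compact sets independently of $\tau$ and $Y$. Deforming the contour in the Fourier inversion formula gives the identity (cf. \cite{S})
\begin{equation}\label{delta}
\delta_0=(2\pi)^{-d}\int_{|Y|=1}\int_0^\infty k_{\tau,Y}\,\tau^{d-1}d\tau\,dY.
\end{equation}
Define $\widetilde F_{\tau,Y}(s,t)$ as $F_{\tau,Y}(sa_t)$, but with the cutoff $\chi(\exp(v)s)$ in place of $\chi(\exp v)$. Taking $\exp(v)s$ as the variable of integration, we see that $\widetilde F_{\tau,Y}$ is holomorphic in $s$ near $1$. There is $b>0$ such that, for $s=\exp m$ near $1$ and locally uniformly in $t<0$,
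\[
\widetilde F_{\tau,Y}=O(e^{\tau(-\ip Y{\im m}+C|m|^2)}),\qquad P\widetilde F_{\tau,Y}=O(e^{-b\tau}),
\]
and $\widetilde F_{\tau,Y}-F_{\tau,Y}=O(e^{-b\tau})$ for real $s$. The same holds for derivatives in $t$.

Suppose that for some $j$ we had $F_{\tau,Y}=O(e^{-\tau/j})$, uniformly in $Y$, on each compact subset of $X^-\cap B(o,1/j)$. By (B) the derivatives would decay at the same rate. By the two constants estimate, $\widetilde F_{\tau,Y}(s,t)$ and its $t$--derivatives would decay exponentially for $s$ in a complex neighborhood of $1$ that is independent of small $t<0$. By (\ref{delta}) the Cauchy data of $F$ at $t$ would be holomorphic on that neighborhood. Then (C) would extend $F$ across $o$.

So for each $j$ there are $\tau\to\infty$, unit vectors $Y_{j,\tau}$, and points $\sigma_{j,\tau}a_{t_{j,\tau}}o$ in a compact subset of $X^-\cap B(o,1/j)$, with $\sigma_{j,\tau}\in\Sigma_0$, at which $|F_{\tau,Y_{j,\tau}}|\geq e^{-\tau/j}$. Passing to subsequences we may assume that $t_{j,\tau}$ converges and that $Y_{j,\tau}=Y+o(1)$. Put $f_{j,\tau}(g)=F_{\tau,Y_{j,\tau}}(\sigma_{j,\tau}g)$. Then 1 and 2 hold.

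For 3, let $G$ be the holomorphic solution of $PG=0$ that has the Cauchy data of $\widetilde F_{\tau,Y_{j,\tau}}$ at $t_{j,\tau}$. By (C), on a fixed neighborhood of the origin,
\[
\tau^{-1}\log|G(\exp m,t)|\leq-\ip Y{\im m}+C|m|^2+C|t|+o(1),
\]
and $G-\widetilde F_{\tau,Y_{j,\tau}}=O_j(e^{-b\tau})$ for real $t\leq t_{j,\tau}$. The orbits $\Sigma o$ and $\Sigma_0o$ are tangent at $o$. Hence the point $\sigma_{j,\tau}s(v)a_{t_{j,\tau}}o$ has $\Sigma_0$--coordinates $m=v+O(|v|^2)+o(1)$ and $t=O(|v|^2)+o(1)$. For real $v$ we have $t\leq t_{j,\tau}$, by (\ref{below}). The change of frame multiplies a solution by a bounded holomorphic matrix. This gives 3 with $|v|^2$ in place of $|v||\im v|$. Finally $G_{j,\tau}$ is bounded at real points, so the two constants estimate, on balls of radius comparable to $|v|$, gives the stated bound.
\end{proof}

\section{Proof of the extension theorem}

Let $Y$ and $f=f_{j,\tau}$ be as in Lemma \ref{packets}, and let $\fz$ be the centralizer of $H$ and $Y$. Take a frame with $c\in\fz$ and a subspace $\fs_Z\subset\fs_L\cap\fz$. Write $m=m_Z+m_1$ for the orthogonal decomposition of $m\in\fs_L$ with respect to $\fs_Z$. Put
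\[
\omega(V,V')=\ip{Y}{[V,V']}\qquad(V,V'\in\fs_L).
\]
The space $\fs_Z$ lies in the radical of $\omega$.

Grade $\fn'$ by the heights of roots. Let $R$ be a sum of even powers of the coordinates on $\fn'$, homogeneous for this grading and positive away from $0$. Write $n*n'$ for the group law. Then $R(n*n')-R(n)$ has lower weighted degree in $n$. Hence, for real $n$ and complex $n'$,
\begin{equation}\label{poly}
\re R(n*n')\geq\tfrac12R(n)-C(n'),
\end{equation}
where $C(n')$ is locally bounded and tends to $0$ with $n'$.

For $\delta,\varepsilon\in(0,1]$ and $Y'\in H^\perp$ put
\[
\Phi(s(v))=\delta R(n)+\varepsilon\ip{m_Z}{m_Z}+\ip{m_1}{m_1}+i\ip{Y'}{v}.
\]
Let $\chi(s(v))=\chi_1(n)\chi_2(m)$ be a cutoff function, where $\chi_1=1$ on $\{\delta R\leq1\}$, and $\chi_2$ has small fixed support and equals one near $0$. With a right Haar measure on $\Sigma$, set
\[
T(s,t)=\int_\Sigma\chi(\sigma)e^{-\tau\Phi(\sigma s^{-1})}f(\sigma a_t)\,d\sigma .
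\]
By (\ref{below}) and (B), $T$ is holomorphic for $s=s(n+m)$, with $n\in\fn'_\C$ arbitrary and $m$ complex and small, and for $t=x+iy$ in the sector $-2r<x<0$, $|y|<c_1|x|$. Here $r$ and $c_1\leq\frac12$ are small and fixed.

\medskip
\emph{I. For fixed $\delta,\varepsilon$ one can choose $Y'=Y+o(1)$ so that $|T(1,t_{j,\tau})|\geq e^{-o(1)\tau}$.}

As a function of $Y'$, $T(1,t)$ is a Fourier transform. So $f(a_t)$ is a constant times $\tau^d\int T(1,t)\,dY'$. By property 2 it suffices to show, for each $\eta>0$, that the integral over $|Y'-Y|\geq\eta$ decays exponentially, at a rate independent of large $j$.

Choose $r_1$ small compared with $\eta$. On $|v|\geq r_1/2$ the real part of $\Phi$ is bounded below by a positive constant. On $|v|\leq r_1$ replace $f$ by $G_{j,\tau}$. Then move the contour by $-i\lambda\chi_0(v)(Y'-Y)/|Y'-Y|$, where $0\leq\chi_0\leq1$ is supported in $|v|<r_1$ and equals one for $|v|\leq r_1/2$. By property 3 the exponent, divided by $\tau$, is at most $-\lambda\eta+C\lambda(r_1+\lambda)+o(1)$ where $|v|\leq r_1/2$. It is negative elsewhere if $\lambda$ is small. So $T(1,t_{j,\tau})$ decays exponentially, uniformly in these $Y'$. Integration by parts also gives the bound $O_j(\tau^C|Y'|^{-2d-2})$ for large $Y'$. The geometric mean of the two bounds is integrable, and I follows.

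\medskip
Make this choice, and let $u_j$ be the upper limit of $\tau^{-1}\log|T|$ as $\tau\to\infty$.

\medskip
\emph{II. There are $b>0$ and a neighborhood of $s=1$, depending on $\varepsilon$ but not on $\delta$, on which the following hold for large $j$. The function $u_j$ is at most $-2b$ when $\re t=-r$. At points where $u_j>-2b$, all covectors of $u_j$ are nilpotent.}

When $\re t=-r$, (B) shows that $f(\exp n\exp m\,a_t)$ is holomorphic in $m$ on a neighborhood of $0$ that is independent of $n$. Move the $m$--contour near $0$ a small fixed distance in the direction $-iY$. With (\ref{poly}), this gives the first assertion.

For real $s$, substitute $\sigma s$ for $\sigma$ in the integral. The operators in (A) are left invariant, so when they are applied to $T$ only terms involving derivatives of $\chi$ remain. By analytic continuation this is also true for complex $s$. On the support of those derivatives $\re\Phi(\sigma s^{-1})\geq2b$, by (\ref{poly}). The second assertion now follows from Lemma \ref{symbol}.

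\medskip
\emph{III. There is a psh function $w$ near $0$ in $(\fs_L)_\C$ with $w(0)=0$ and
\begin{equation}\label{bound}
w(m)\leq-\ip Y{\im m}+C|m_1||\im m_1|+\varepsilon|\im m_Z|^2+O_\varepsilon(|m|^3),
\end{equation}
where $C$ is independent of $\varepsilon$. Regard $w$ as a function on the complexification of $\Sigma_L$. Suppose that $m$ is near $0$, that $w(m)>-b$, and that $\eta\in(\fl\cap\fp\cap H^\perp)_\C$ is a covector of $w$ at $\exp m$ that is close to $iY$. Then $\nu H+\eta$ is nilpotent, where $\nu$ is the square root of $-\ip\eta\eta$ close to $1$.}

Put $q(t)=-\log(c_1^2x^2-y^2)$. This function is positive on the sector and tends to $+\infty$ at its sides and its vertex. Choose $\kappa_j\to0$ with $\kappa_jq(t_j)\to0$, and define
\[
w_j(s)=\max\Big\{-b,\ \sup_{\re t\geq-r}\big(u_j(s,t)-\kappa_jq(t)\big)\Big\}.
\]
These functions are psh. Let $w^\delta$ be their upper limit, and let $w$ be the upper limit of $w^\delta$ along a sequence $\delta\to0$. By I, $w(1)\geq0$.

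The function $u_j(s,t)$ is at most the supremum of $-\re\Phi(\sigma s^{-1})$ over the support of $\chi$. Since $N'$ is normal, the $\Sigma_L$--component of $\sigma s(n+m)^{-1}$ does not depend on $n$. By (\ref{poly}) the term $\delta R$ contributes at most $\delta$ times a locally bounded function of $n$. Also $Y\perp\fn'$. Hence $w(s(n+m))$ is bounded above independently of $n\in\fn'_\C$, and so it does not depend on $n$. Next,
\[
\log(\exp m'\exp(-m))=m'-m-\tfrac12[m',m]+O\big(|m||m'|(|m|+|m'|)\big).
\]
Insert this in $\Phi$, use $|\omega(m',\im m)|\leq C|m'_1||\im m_1|$, and maximize over real $m'$. The result is (\ref{bound}), and in particular $w=0$ at the origin.

A covector $\eta$ of the restriction of $w$ to $\Sigma_L$ gives a covector of $w$ that vanishes on $\fn'$. By Lemma \ref{stable} it is a limit of covectors $\eta'$ of functions $w_j$, at points $s$ where $w_j>-b$. By II, the supremum defining $w_j(s)$ is attained at a point $t$ with $\re t>-r$. So $u_j$ has at $(s,t)$ the covector
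\[
\nu'H+\eta'_t,\qquad\nu'=\kappa_j(q_x-iq_y),
\]
where $\eta'_t$ is $\eta'$ composed with $Ad(a_t)$. This covector is nilpotent by II, so $\nu'^2=-\ip{\eta'_t}{\eta'_t}$, which is close to $1$. But $q_x>0$ throughout the sector. Hence $\nu'$ is close to $+1$. It follows that $|q_y|\leq q_x$, that is, $|y|\leq c_1^2|x|$. Then $q_x\leq C/|x|$, and so $|t|\leq C\kappa_j\to0$. Passing to the limit proves III.

\medskip
\emph{IV. The element $\xi=H+iY$ is nilpotent.}

Apply III with $c=0$, $\fs_Z=0$ and $\varepsilon=1$. By (\ref{bound}), $iY$ is a covector of $w$ at $0$.

\medskip
Now take $\fa'$, $\fa$ and $c$ as in Lemma \ref{levi}. Order the roots lexicographically using $c$, then $H$, then $\fa'$. Let $\fs_Z$ be the sum of $\fa'$ and its positive weight spaces in $\fz\cap\fl$. By the Iwasawa decomposition of $\fz\cap\fl$, the space $\fs_Z$ corresponds to $\fz\cap\fl\cap\fp$ under our identification. The space $\fe$ of Proposition \ref{cone} becomes a subspace of $(\fs_L)_\C$.

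\medskip
\emph{V. There is a psh function $w_0$ on $(\fs_L)_\C$ with $w_0(0)=0$ and $w_0(m)\leq C|m||\im m|$ that satisfies (\ref{twisted}), with $p$ as in Proposition \ref{cone}.}

For fixed $\varepsilon$ take the upper limit, along a sequence $\lambda\to0$, of
\[
\lambda^{-2}\big(w(\lambda m)+\lambda\ip Y{\im m}\big).
\]
Let $\zeta$ be a covector of the limit at $m$. By Lemma \ref{stable}, $w$ has covectors $iY+\lambda\zeta+o(\lambda)$, in exponential coordinates, at points $\lambda m+o(\lambda)$. In these coordinates the left invariant vector field $V$ equals $V+\frac12[m',V]+O(|m'|^2)$ at $m'$. So in the left trivialization the covectors are
\[
iY+\lambda\ell+o(\lambda),\qquad\ell=\zeta+\tfrac i2\omega(m,\cdot).
\]
By III, $\ell+\ell_0H$ lies in the tangent cone $\mathcal C$, where $\ell_0=-i\ip Y\ell$.

Let $w_0$ be the upper limit of these functions along a sequence $\varepsilon\to0$. Its covectors have the same property, and $w_0(0)=0$. By (\ref{bound}), $w_0(m)\leq C|m_1||\im m_1|$. Therefore $w_0$ does not depend on $m_Z$, and $\ell$ vanishes on $\fs_Z$. Thus $\ell+\ell_0H$ is orthogonal to $\fz'$. Since $\fe\perp H$, Proposition \ref{cone} gives (\ref{twisted}).

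\medskip
\emph{VI. If $v=a+ib\in\fe$ is non-zero, then $\omega(a,b)>0$.}

Regard $a$ as an element of $\fp$, and write $a=a_0+\sum_\gamma a_\gamma$ with $a_0\in\fa$ and $a_\gamma=X_\gamma-\theta X_\gamma$. The sum is over the positive roots of $\fl$, for which $\gamma(H)\geq0$. The element of $\fs_L$ that corresponds to $a$ is $a+Ja$, where $Ja=\sum(X_\gamma+\theta X_\gamma)$. The equation $[\xi,v]=0$ says that $[Y,b]=[H,a]$ and $[Y,a]=-[H,b]$. Therefore
\begin{align*}
\omega(a,b)&=\ip Y{[Ja,b]+[a,Jb]}=-\ip{Ja}{[H,a]}-\ip{Jb}{[H,b]}\\
&=\sum_\gamma\gamma(H)\big(|a_\gamma|^2+|b_\gamma|^2\big).
\end{align*}
If this is zero then $v$ commutes with $H$, hence with $Y$. Then $v\in\fz'\cap\fe=0$.

\medskip
Assertions V and VI contradict Lemma \ref{flat}. This proves Theorem \ref{hartogs}.

\begin{corollary}\label{estimate}
If $H$ is good, there are a compact set $D\subset\{\varphi_H<0\}$ and a constant $C$ such that $|F(o)|\leq C\sup_D|F|$ for every solution $F$ on $X$.
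\end{corollary}

\begin{proof}
The solutions on $X^-$ form a Fr\'echet space. Consider those that have a holomorphic extension, bounded by $k$, to the complex ball of radius $1/k$ about $o$. They form a closed, convex, symmetric set, and by Theorem \ref{hartogs} these sets cover the space. By Baire's theorem one of them contains a set $\{\sup_D|F|\leq\epsilon\}$ with $D$ compact. If $F$ is a solution on $X$, its extension agrees with $F$ at $o$, by analyticity.
\end{proof}

\section{Moderate growth}

Let $\Gamma$ be an irreducible lattice in $G$. A function $f$ has moderate growth if $|f(g)|\leq C\|g\|^N$ for some $C$ and $N$, where $\|g\|$ is the operator norm of $Ad(g)$. There is nothing to prove if $\Gamma$ is cocompact, so assume that it is not. By Margulis' theorem \cite{Ma} there is a $\Q$--simple, $\Q$--isotropic adjoint group $\mathbf G$ such that $Ad(G)=\mathbf G(\R)^0$ and $Ad(\Gamma)$ is arithmetic. We say that $\Gamma$ has an \emph{exceptional cusp} if some exceptional parabolic subgroup is defined over $\Q$. This depends only on the commensurability class of $\Gamma$. Since all choices of $K$ are conjugate, the choice does not matter in what follows.

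Fix a minimal parabolic $\Q$--subgroup. Let $\fa_\Q$ be the Lie algebra of its split component, which we may assume to lie in $\fp$, and let $H_0:X\to\fa_\Q$ be the associated Iwasawa projection. Let $\alpha$ run through the simple $\Q$--roots and let $\varpi_\alpha\in\fa_\Q$ be the fundamental weights. Let $\mathcal H$ be the set of unit vectors in the closed positive chamber. For $H\in\mathcal H$ we have $\varphi_H=\ip H{H_0(\cdot)}$.

\begin{lemma}\label{exhaust}
There is a continuous $\Gamma$--invariant function $\phi$ on $X$, with $\phi(x)\leq C(1+d(o,x))$, whose sublevel sets are compact modulo $\Gamma$, and which has the following property. For each $x$ with $\phi(x)$ large there are $g\in G$ with $go=x$ and $H\in\mathcal H$ such that, for every fixed $\rho$,
\[
\phi(gy)=\phi(x)+\varphi_H(y)+O_\rho(1/\phi(x))\qquad(d(o,y)\leq\rho).
\]
\end{lemma}

\begin{proof}
For each $\alpha$ choose an irreducible rational representation whose highest weight space is a line, of weight $N_\alpha\varpi_\alpha$, stabilized by the maximal parabolic subgroup attached to $\alpha$. Choose in it a $\Gamma$--stable lattice and a $K$--invariant norm. Define $\Lambda:X\to\fa_\Q$ by
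\[
\ip{\varpi_\alpha}{\Lambda(go)}=-N_\alpha^{-1}\log\min_v\|g^{-1}v\|,
\]
where $v$ runs through the non-zero lattice vectors. This map is $\Gamma$--invariant and Lipschitz.

By reduction theory \cite{B1}, $X$ is covered modulo $\Gamma$ by finitely many translates $g_i\mathfrak S$ of a Siegel set, with $g_i$ rational. Every weight other than the highest is lower than it by $\alpha$ plus a sum of positive roots. So, for $z$ within distance $\rho$ of $\mathfrak S$,
\begin{equation}\label{red}
\ip{\varpi_\alpha}{\Lambda(g_iz)}=\ip{\varpi_\alpha}{H_0(z)}+c_{i,\alpha}+O_\rho(1),
\end{equation}
and the error term is zero when $\alpha(H_0(z))\geq C_\rho$. Indeed, in that case the minimum is attained on the highest weight line.

Let $\Lambda^+$ be the point of the closed chamber nearest to $\Lambda$, and put $\phi=|\Lambda^+|$. By (\ref{red}), $\Lambda^+(g_iz)=H_0(z)+O(1)$ on $\mathfrak S$. This gives the first assertions. The function $\Lambda\mapsto\frac12|\Lambda^+|^2$ has the Lipschitz gradient $\Lambda^+$. Hence, with $H=\Lambda^+(x)/\phi(x)$ and $d(x,x')\leq\rho$,
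\[
\phi(x')=\phi(x)+\ip H{\Lambda(x')-\Lambda(x)}+O_\rho(1/\phi(x)).
\]
We may assume that $x=g_ipo$, with $po\in\mathfrak S$ and $p$ in the minimal parabolic subgroup. Write $H=\sum h_\alpha\varpi_\alpha$. If the error term in (\ref{red}) is non-zero at a point within distance $\rho$ of $po$, then $\alpha(H_0(po))=O_\rho(1)$, and so $h_\alpha=O_\rho(1/\phi(x))$. We may therefore replace $\Lambda(g_ipy)-\Lambda(x)$ by $H_0(py)-H_0(po)=H_0(y)$. Take $g=g_ip$.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be an irreducible lattice in $G$ with no exceptional cusp. Then every smooth function on $\Gamma\backslash G$ that is $K$--finite and $Z(\fg)$--finite has moderate growth.
\end{theorem}

\begin{proof}
Such a function is a component of a left $\Gamma$--invariant solution $F$ on $X$, for suitable $E$ and $\mathcal I$.

Every $H\in\mathcal H$ is good. It has a non-zero component in each simple ideal, because $\mathbf G$ is a restriction of scalars of an absolutely simple group and $\fa_\Q$ is embedded diagonally. It is not exceptional, because it defines a rational parabolic subgroup.

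The compact set of Corollary \ref{estimate} for $H$ lies in $\{\varphi_{H'}\leq-2\eta\}$ for some $\eta>0$ and all $H'$ near $H$. Since $\mathcal H$ is compact, there are $\rho$, $\eta$ and $C$ such that
\[
|F'(o)|\leq C\sup\{|F'(y)|\mid d(o,y)\leq\rho,\ \varphi_H(y)\leq-2\eta\}
\]
for all $H\in\mathcal H$ and all solutions $F'$ on $X$. Apply this to $F'(\cdot)=F(g\,\cdot)$, with $g$ and $H$ as in Lemma \ref{exhaust}. When $\phi(x)$ is large we obtain
\[
|F(x)|\leq C\sup\{|F(x')|\mid\phi(x')\leq\phi(x)-\eta\}.
\]
The supremum of $|F|$ on $\{\phi\leq R\}$ is finite for every $R$, and we have just shown that it grows at most exponentially in $R$. As $\phi(x)\leq C(1+d(o,x))$, the function $F$ has moderate growth.
\end{proof}

\section{Counterexamples at an exceptional cusp}

Assume now that $Q=MAU$ is an exceptional parabolic subgroup defined over $\Q$. We may take $G$ adjoint, and the Levi factor $MA$ rational and $\theta$--stable. Put $K_M=K\cap M$. Let $\beta$ be as in Definition \ref{exc}, and in this section let $a_r=\exp(r\beta^\vee)$. The coroot grades $Lie(U)$ as $\fg_1\oplus\fg_2\oplus\fg_3$, where $\fg_3=0$ except in type $G_2$. The space $\fg_2$ is the root space of $\beta$, so $M$ acts on it through a compact group. Let $M_1$ be the identity component of the kernel of this action.

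\begin{lemma}\label{theta}
There are a subgroup $\Gamma_1$ of finite index in $\Gamma$ and a non-zero space $\mathcal V$ of $K_M$--finite smooth functions of moderate growth on $(\Gamma_1\cap Q)\backslash MU$ with the following properties. It is a unitarizable $(Lie(MU),K_M)$--module with finite $K_M$--multiplicities. The sum of the squares of an orthonormal basis of $\fg_2$ acts on it by a negative scalar.
\end{lemma}

\begin{proof}
Let $\psi\neq0$ be a rational linear form on $\fg_2$. The form $\psi([\cdot,\cdot])$ on $\fg_1$ is symplectic, by the representation theory of the $\mathfrak{sl}_2$ attached to $\beta$, and $M_1$ preserves it. So $U$ has a rational Heisenberg quotient, and we have the oscillator representation of the metaplectic cover of $M_1U$. It is realized by theta series of moderate growth \cite{We}. Up to a character, $K_1=K\cap M_1$ acts on its Fock model as on the polynomials on $\fg_1$, for a $K_1$--invariant complex structure. The $K_1$--multiplicities are finite if the only invariant holomorphic polynomials are the constants. By the classification of real forms there are three cases.

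1. $\fg$ is Hermitian or is the split form of $G_2$. A circle in $K_1$ acts on $\fg_1$ by complex scalars, so the tensor square of the oscillator representation also has finite multiplicities. Let $\mathcal V_1$ be spanned by products of two theta series. These are functions on $M_1U$ itself, and they are invariant under a congruence subgroup.

2. $\fg=\mathfrak{sp}(p,q)$. Here $M_1=Sp(p-1,q-1)$. The group $K_1$ is transitive on the product of the unit spheres of two summands of $\fg_1$, so the invariants are constant. The rational group underlying $M_1$ preserves a Hermitian form over the imaginary quadratic field determined by $\psi$, and the adelic metaplectic cover splits over it \cite{Ku}. Let $\mathcal V_1$ be the space of theta series. They are invariant under a congruence subgroup.

3. $\fg$ is $\mathfrak{sp}(2n,\C)$ or the complex form of $G_2$. Here $M_1$ is $Sp(2n-2,\C)$ or $SL(2,\C)$. It is simply connected, and $K_1$ is transitive on the unit sphere of $\fg_1$. Again let $\mathcal V_1$ be the space of theta series. Under a congruence subgroup they transform by the Kubota character, which compares the rational and the compact open splittings of the metaplectic cover. Since $Q$ is rational, $\mathbf G$ comes from a split group over an imaginary quadratic field. The metaplectic double cover of the simply connected split group \cite{Mat} restricts to that of $M_1$, because $M_1$ contains the $SL_2$ of a long root. So the character extends to a congruence subgroup of $G$, and we pass to its kernel.

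In each case we obtain $\Gamma_1$ such that $\Gamma_1\cap Q\subset M_1U$ and $\mathcal V_1$ is left invariant under $\Gamma_1\cap Q$. Now $M_1U$ is normal in $MU=M_1UK_M$. Let $\mathcal V$ be the module induced from $\mathcal V_1$, realized as the $K_M$--finite functions $\vartheta$ such that $x\mapsto\vartheta(xk)$ lies in $\mathcal V_1$ for each $k\in K_M$. Its multiplicities are finite by Frobenius reciprocity. The last property holds because $K_M$ preserves the norm of $\psi$.
\end{proof}

\begin{theorem}\label{counter}
If $\Gamma$ has an exceptional cusp, then for some subgroup $\Gamma_1$ of finite index there is a $K$--finite, $Z(\fg)$--finite smooth function on $\Gamma_1\backslash G$ that does not have moderate growth.
\end{theorem}

\begin{proof}
Choose an irreducible unitary $K$--module $E$ such that $\mathcal W=(\mathcal V\otimes E)^{K_M}$ is non-zero. This space is finite dimensional. A function $r\mapsto F_r\in\mathcal W$ defines a function on $(\Gamma_1\cap Q)\backslash G$ by
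\[
F(xa_rk)=k^{-1}F_r(x)\qquad(x\in MU,\ k\in K).
\]
On such functions $Z(\fg)$ acts by ordinary differential operators whose coefficients are polynomials in $e^r$ with values in $\mathrm{End}(\mathcal W)$. Up to normalization, the eigenvalue equation for the Casimir operator is
\begin{equation}\label{ode}
F_r''-2\rho F_r'=(B(r)+\lambda)F_r .
\end{equation}
Here $\rho>0$, and $-B(r)$ is the connection Laplacian along the orbits of $MU$. It is a sum of squares of skew-Hermitian operators on $\mathcal V\otimes E$. The operators that come from $\fg_2$ have the form $e^{2r}X+k_X$, with $X\in\fg_2$ acting on $\mathcal V$ and $k_X\in\fk$ acting on $E$. By Lemma \ref{theta}, $B(r)\geq ce^{4r}-C$ with $c>0$.

In the variable $e^r$, equation (\ref{ode}) has a regular singularity at $0$. So for given $\nu>\rho$ and large $\lambda>C$, the solutions that are $O(e^{\nu r})$ as $r\to-\infty$ form a non-zero finite dimensional space. This space is stable under $Z(\fg)$. Let $F$ be a non-zero element of it, and put $y(r)=\|F_r\|^2$. Then
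\[
y''-2\rho y'\geq2(ce^{4r}+\lambda-C)y\geq0 .
\]
Since $e^{-2\rho r}y'\to0$ at $-\infty$, we get $y'\geq0$, and then $y''\geq2ce^{4r}y$. So $y$ grows faster than every $e^{Nr}$ as $r\to+\infty$. As $\mathcal W$ is finite dimensional, the same is true of $\sup_{x\in\Omega}|F_r(x)|$ for some compact set $\Omega\subset MU$.

Consider the series
\[
f(g)=\sum_{\gamma\in(\Gamma_1\cap Q)\backslash\Gamma_1}F(\gamma g).
\]
Write $\gamma g=xa_rk$. Locally in $g$, only finitely many terms have $r>0$. For the other terms, the lattice $Ad(x^{-1})\fg_\Z$ has no non-zero vector shorter than a fixed negative power of $\|g\|e^{-r}$. By reduction theory, $x$ can then be chosen in its coset with $\|x\|\leq C(\|g\|e^{-r})^N$ (compare \cite{BL}). The functions in $\mathcal V$ have moderate growth, so these terms are bounded by $C\|g\|^{N'}e^{(\nu-N')r}$, with $N'$ independent of $\nu$. For large $\nu$ their sum is dominated by $C\|g\|^{N'}$ times a convergent Eisenstein series, and so it has moderate growth.

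Thus the series converges locally uniformly. By ellipticity $f$ is smooth, and it is $K$--finite and $Z(\fg)$--finite. If $g\in\Omega a_r$ with $r$ large, then only the identity coset has positive $A$--coordinate. On this set $f-F$ therefore has moderate growth, while $F$ does not. Some component of $f$ is the required function.
\end{proof}

For $\Gamma=Sp(4,\Z)$ it is not necessary to pass to a subgroup. The group $Q$ is the Klingen parabolic subgroup. Take for $\mathcal V$ the module generated by a holomorphic Jacobi cusp form of even weight and positive index, for example of weight $10$ and index $1$. It is invariant under all of $\Gamma\cap Q$ and has the properties in Lemma \ref{theta}, so the proof applies with $\Gamma_1=\Gamma$.

\section{Application to the CW globalization}

For a Harish-Chandra module $V$ let $V^\infty$ be its CW globalization. We use the following form of the CW theorem (\cite{W1}, 11.6; \cite{W2}, Section 11). A functional on $V$ extends continuously to $V^\infty$ if and only if it has matrix coefficients on $G$ and these are $O(\|g\|^N)$, with $N$ independent of the vector.

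\begin{corollary}
For an irreducible lattice $\Gamma$ in $G$ the following are equivalent.

1. $\Gamma$ has no exceptional cusp.

2. For every subgroup $\Gamma_1$ of finite index and every Harish-Chandra module $V$, each $(\fg,K)$--homomorphism $V\to C^\infty(\Gamma_1\backslash G)$ extends to a continuous $G$--homomorphism $V^\infty\to C^\infty(\Gamma_1\backslash G)$.
\end{corollary}

\begin{proof}
Assume 1. By Theorem \ref{main} the images of finitely many generators of $V$ have moderate growth. By a theorem of Harish-Chandra each of them is fixed by convolution with some element of $C_c^\infty(G)$. So all their derivatives satisfy bounds with one exponent. Evaluation at the identity therefore extends to a continuous functional $\ell$ on $V^\infty$. The map that sends $v$ to $g\mapsto\ell(gv)$ is the required extension.

If 1 fails, the function of Theorem \ref{counter} generates a Harish-Chandra module. Its inclusion in $C^\infty(\Gamma_1\backslash G)$ cannot extend, since all continuous matrix coefficients of $V^\infty$ have moderate growth.
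\end{proof}

Finally, suppose that $\Gamma$ is a congruence subgroup with no exceptional cusp. Theorem \ref{main} and Franke's theorem \cite{F} show that \emph{every} $K$--finite, $Z(\fg)$--finite function on $\Gamma\backslash G$ is a finite sum of cusp forms and Laurent coefficients of cuspidal Eisenstein series.

\begin{thebibliography}{99}
\bibitem{AG} A. Andreotti and H. Grauert, Algebraische K\"orper von automorphen Funktionen, Nachr. Akad. Wiss. G\"ottingen (1961), 39--48.
\bibitem{BK} J. Bernstein and B. Kr\"otz, Smooth Fr\'echet globalizations of Harish-Chandra modules, Israel J. Math. 199 (2014), 45--111.
\bibitem{BL} J. Bernstein and E. Lapid, On the meromorphic continuation of Eisenstein series, arXiv:1911.02342.
\bibitem{B1} A. Borel, Introduction aux groupes arithm\'etiques, Hermann, 1969.
\bibitem{B2} A. Borel, Pseudo-concavit\'e et groupes arithm\'etiques, in Essays on Topology and Related Topics, Springer, 1970.
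\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{F} J. Franke, Harmonic analysis in weighted $L_2$--spaces, Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 181--279.
\bibitem{H} L. H\"ormander, Notions of Convexity, Birkh\"auser, 1994.
\bibitem{KK} M. Kashiwara and T. Kawai, On the boundary value problem for elliptic system of linear differential equations I, II, Proc. Japan Acad. 48 (1972) and 49 (1973).
\bibitem{Ko} M. Koecher, Zur Theorie der Modulformen $n$-ten Grades I, Math. Z. 59 (1954), 399--416.
\bibitem{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. 93 (1971), 753--809.
\bibitem{Ku} S. Kudla, Splitting metaplectic covers of dual reductive pairs, Israel J. Math. 87 (1994), 361--401.
\bibitem{Ma} G. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.
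\bibitem{Mat} H. Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, Ann. Sci. \'Ecole Norm. Sup. 2 (1969), 1--62.
\bibitem{MW} R. Miatello and N. Wallach, Automorphic forms constructed from Whittaker vectors, J. Funct. Anal. 86 (1989), 411--487.
\bibitem{MT} S. D. Miller and T. Trinh, On the nonexistence of automorphic eigenfunctions of exponential growth on $SL(3,\Z)\backslash SL(3,\R)/SO(3,\R)$, Res. Number Theory 5 (2019).
\bibitem{S} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).
\bibitem{T} F. Treves, Basic Linear Partial Differential Equations, Academic Press, 1975.
\bibitem{W1} N. Wallach, Real Reductive Groups II, Academic Press, 1992.
\bibitem{W2} N. Wallach, Dependence on parameters of CW globalizations of families of Harish-Chandra modules and the meromorphic continuation of $C^\infty$ Eisenstein series, arXiv:1902.01871.
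\bibitem{We} A. Weil, Sur certains groupes d'op\'erateurs unitaires, Acta Math. 111 (1964), 143--211.
\end{thebibliography}

\end{document}
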